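\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{nosep}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Fsf}{\mathsf{F}}
\newcommand{\bR}{\beta_{\mathrm R}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rd}{Rd}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}{Claim}

\begin{document}

\title{First-order roughening at arbitrary tilt\\ for concave solid-on-solid models}
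\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the integer-valued $p$-SOS model on $\Z^2$ with $0<p<1$ and show that two standard predictions fail for it. First, a tilt does not remove the roughening transition: the bulk of the interface roughens at the same temperature for every tilt. The slope is carried by macroscopic cliffs, which obey a large deviation principle with a branched transport cost. Second, for small $p$ the transition is of first order rather than of Kosterlitz--Thouless type. There is a latent heat, and the zero-tilt interface is still localized at the transition point. At every higher temperature the variance is asymptotically at least $e^{c/p}\ln N$, uniformly in the boundary data. The main tool is a proof of logarithmic delocalization by error correction, which applies in dependent environments containing arbitrarily large rigid regions.
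\end{abstract}

\section{Introduction and results}

\subsection{Roughening transitions}

An integer-valued interface $\phi:\Z^2\to\Z$ with flat boundary data is typically localized at low temperature \cite{BW82} and logarithmically delocalized at high temperature \cite{FS81}. Two features of this roughening transition are commonly taken to be universal.

The first is its nature. The transition should be of Kosterlitz--Thouless type: the free energy is smooth, the interface is already rough at the transition point, and the coefficient of the logarithm jumps there from zero to a universal value.

The second is that a generic tilt destroys the transition. Tilted boundary data should force a positive density of long steps into the system, and their fluctuations should make the interface rough at every temperature.

We show that both features can fail in one of the standard families of nearest-neighbour models, and we determine what happens instead.

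\subsection{\texorpdfstring{$p$-SOS models}{p-SOS models}}

Let $\Lambda\subset\Z^2$ be finite, let $E(\Lambda)$ be the set of edges with an endpoint in $\Lambda$, and let $\xi,\zeta\in\R^{\Z^2}$. The $p$-SOS model at inverse temperature $\beta$ is the probability measure
\[
\mu^{\xi,\zeta}_{\Lambda;\beta}(\phi)=\frac{e^{-\beta H_\xi(\phi)}}{Z^{\xi,\zeta}_{\Lambda;\beta}},\qquad
H_\xi(\phi)=\sum_{e\in E(\Lambda)}|\nabla_e\phi|^p ,
\]
on functions with $\phi_i\in\zeta_i+\Z$ in $\Lambda$ and $\phi=\xi$ outside. We omit $\zeta$ when it vanishes, and write $\Lambda_N=\{-N,\dots,N\}^2$. Tilt $u\in\R^2$ means $\xi_i=u\cdot i$.

For convex interactions the picture above is well supported. At zero tilt and for a class of potentials including $1\le p\le2$, Lammers \cite{L23} proved that the transition is sharp and that the model is delocalized at the transition point; see also \cite{DL26}. Sheffield \cite{S05} proved roughness at irrational tilts at all temperatures. For $p=1$, low temperature and tilts with two non-zero components, Laslier and Lubetzky \cite{LL26} recently obtained a Gaussian free field limit.

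For $p<1$, the delocalization results we know of concern high temperature. Ott and Schweiger \cite{OS25} proved a logarithmic lower bound on the variance for small $\beta$ and all $0<p\le 2$, uniformly in $\xi$ and $\zeta$. They also record the expectation that tilted $p$-SOS interfaces remain delocalized at large $\beta$. Dario, van Engelenburg and Garban \cite{DEG26} proved high-temperature delocalization for general mixtures of Gaussians, also on percolation configurations.

First-order transitions have been established by reflection positivity for Potts models \cite{KS82}, for nonlinear XY models \cite{ES02}, and for real-valued non-convex gradient fields \cite{BK07}. That method separates two phases by their local energy. To identify such a transition as a roughening transition, one must also control the large-scale fluctuations of an integer-valued field right up to coexistence.

\subsection{Main results}

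Let $0<p<1$. The probability $\mu^0_{\Lambda_N;\beta}(\phi_0=0)$ decreases in $N$ and increases in $\beta$ (Lemma~\ref{lem:mono}). We define the zero-tilt roughening point by
\[
\bR=\bR(p)=\sup\big\{\beta>0:\ \lim_{N}\mu^0_{\Lambda_N;\beta}(\phi_0=0)=0\big\}.
\]
Our first result describes the transition for small $p$.

\begin{theorem}\label{thm:first}
There are $p_0,c>0$ such that the following holds for $0<p<p_0$.
\begin{enumerate}[label=(\roman*)]
\item For every $\beta<\bR$,
\[
\liminf_{N\to\infty}\ \frac1{\ln N}\inf_{\xi,\zeta}\Var_{\mu^{\xi,\zeta}_{\Lambda_N;\beta}}(\phi_0)\ \ge\ e^{c/p}.
\]
\item For every $\beta\ge\bR$, including $\beta=\bR$,
\[
\sup_N\mu^0_{\Lambda_N;\beta}(\phi_0^2)<\infty,\qquad \inf_N\mu^0_{\Lambda_N;\beta}(\phi_0=0)\ge1-e^{-c/p}.
\]
\item The free energy $\Fsf(\beta)=\lim_N|\Lambda_N|^{-1}\ln Z^0_{\Lambda_N;\beta}$ satisfies $\Fsf'(\bR+)-\Fsf'(\bR-)\ge\frac12$.
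\end{enumerate}
Moreover, $p\,\bR(p)\to 1/(2e)$ as $p\to0$.
\end{theorem}

Thus the logarithmic bound of \cite{OS25} holds exactly up to $\bR$, and the jump of its coefficient at $\bR$ can be made arbitrarily large.

The next two results hold for all $p<1$. Fix a continuous $g:\R^2\to\R$ and put $\xi^N_i=Ng(i/N)$. The choice $g(x)=u\cdot x$ gives tilt $u$. We measure rigidity in the bulk by
\[
\pi_N(x,k)=\frac1{|\Lambda_N|}\sum_{i\in\Lambda_N}\mu^{\xi^N}_{\Lambda_N;\beta}\big(|\phi_{i+x}-\phi_i|\le k\big).
\]

\begin{theorem}\label{thm:tilt}
Let $0<p<1$. Then $0<\bR<\infty$, and for every $g$ the following holds.
\begin{enumerate}[label=(\roman*)]
\item If $\beta<\bR$, then $\lim_{|x|\to\infty}\limsup_{N}\pi_N(x,k)=0$ for every $k$.
\item If $\beta>\bR$, then $\lim_{k\to\infty}\inf_{x\in\Z^2}\liminf_{N}\pi_N(x,k)=1$.
\end{enumerate}
\end{theorem}

No plane is subtracted in (ii), so the slope is invisible in the bulk. The last result explains where it has gone. Let $\Omega=[-1,1]^2$. A \emph{step function} is a function that is constant on each piece of a finite partition of $\Omega$ into axis-parallel rectangles. For a step function $v$ with jump set $J_v$, let
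\[
\Ecal_0(v)=\int_{J_v}|v^+-v^-|^p\,d\ell+\int_{\partial\Omega}|v-g|^p\,d\ell .
\]
Equip the measurable functions on $\Omega$ with the metric $\mathrm d(v,w)=\int_\Omega\min(|v-w|,1)$ of convergence in measure. Let $\Ecal(v)$ be the infimum of $\liminf\Ecal_0(v_n)$ over step functions $v_n\to v$. Finally, divide $\Omega$ into $(2N+1)^2$ equal squares, and let $\phi^N$ take the value $\phi_i/N$ on the square with index $i$.

\begin{theorem}\label{thm:ldp}
Let $0<p<1$ and $\beta>0$. Under $\mu^{\xi^N}_{\Lambda_N;\beta}$, the function $\phi^N$ satisfies a large deviation principle with speed $N^{1+p}$ and good rate function $\beta(\Ecal-\min\Ecal)$. If $\Ecal(v)<\infty$, the difference quotients of $v$ in the coordinate directions tend to zero in measure. In particular, for a tilt $u\neq0$, the function $\phi^N$ stays a positive distance away from the plane $x\mapsto u\cdot x$ with probability tending to one.
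\end{theorem}

The rotated gradient of a step function is a flow along $J_v$ with sources on $\partial\Omega$, and $\Ecal_0$ charges $|\text{flow}|^p$ per unit length. So $\Ecal$ is the cost of branched transport \cite{BCM09} for the $\ell^1$ length. It does not depend on the temperature.

These results do not touch the convex case $p\ge1$. We do not know for which $p<1$ the transition is of first order, beyond small $p$. Theorem~\ref{thm:tilt}(ii) concerns height differences, and says nothing about fluctuations of the absolute level of a terrace.

\subsection{Main ideas of the proofs}

The $p$-SOS model is a mixture of integer-valued Gaussian fields with random conductances. As in \cite{AHPS21}, the inequality of Regev and Stephens-Davidowitz \cite{RS17} makes this mixture monotone.

For small $p$, an energy--entropy comparison along spanning forests shows that a typical plaquette is either completely flat or has four huge gradients. In the second case its conductances are tiny. Chessboard estimates then give a Peierls bound for the boundaries between the two types, in the spirit of \cite{KS82}.

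The main difficulty is to prove that the second phase is rough. Near coexistence it contains flat droplets whose cost is little more than their perimeter. The large conductances are therefore not dominated by a dilute Bernoulli percolation, and we have no mixing estimate for them. We instead prove delocalization for every \emph{deterministic} environment that is sparse in the hierarchical sense of G\'acs \cite{G01,DRS12}.

By Poisson summation and \cite{RS17}, this reduces to estimating a linear functional of a Gaussian vector that is observed modulo one. We do so with a multiscale decoder, which detects rounding errors by majority votes over annuli. Links between ordering and statistical reconstruction appear in \cite{GS22,GS24}, and multiscale reconstruction on grids in \cite{AMMSS18}. The grouping of errors into neutral clusters is reminiscent of \cite{FS81}.

The results on tilt rest on $|a+b|^p\le|a|^p+|b|^p$. Boundary data of size $N$ change probabilities by a factor of at most $e^{CN^{1+p}}$, which is too little to affect the bulk.

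Section~\ref{sec:tech} states the two technical results, and Section~\ref{sec:comp} collects comparison inequalities. Sections~\ref{sec:dec} and~\ref{sec:chess} prove the technical results, and Section~\ref{sec:proofs} deduces the theorems above.

\section{Main technical results}\label{sec:tech}

\subsection{General notations}

Distances in $\Z^2$ are taken in the sup norm $|\cdot|$, and $B(x,r)$ is the closed ball. A set is \emph{$*$-connected} if it is connected by steps of sup norm one. A plaquette is identified with its lower left corner. We write $f\cdot h=\sum_if_ih_i$ and $\|\nabla f\|^2=\sum_e(\nabla_ef)^2$. Constants $c,C$ may change from line to line. They are absolute in Sections~\ref{sec:dec} and~\ref{sec:chess}, and in Subsection~\ref{sub:first} unless they carry a subscript. Elsewhere they may depend on $p$, $\beta$ and $g$.

We fix a large absolute constant $a$ and set
\[
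\theta_k=(3/2)^k,\qquad a_k=a^{\theta_k}.
\]
For $R\ge a_3$, let $K=K(R)$ be the largest integer with $a_{K+2}\le R$. Then $a_K^{9/4}\le R\le a_K^4$.

\subsection{Models}

Let $\rho_\beta$ be the one-sided stable law on $(0,\infty)$ defined by
\[
e^{-\beta|x|^p}=\int e^{-\kappa x^2}\rho_\beta(d\kappa).
\]
Then $\rho_{\beta+\gamma}=\rho_\beta*\rho_\gamma$, and
\begin{equation}\label{eq:tail}
\rho_\beta((0,\tau])\le\inf_xe^{\tau x^2-\beta|x|^p}\le\exp\big(-c\tau^{-p/(2-p)}\big).
\end{equation}

Let $G$ be a finite connected multigraph with a root. Given conductances $\kappa_e>0$, let $\PP_{G,\kappa}$ be the law on integer-valued functions vanishing at the root, with weight $\exp(-\sum_e\kappa_e(\nabla_e\phi)^2)$ and normalization $Z_{G,\kappa}$. Put
\[
\nu_{G;\beta}(d\kappa)\propto Z_{G,\kappa}\prod_e\rho_\beta(d\kappa_e).
\]
Sampling $\kappa$ from $\nu_{G;\beta}$ and then $\phi$ from $\PP_{G,\kappa}$ gives the $p$-SOS model on $G$. We denote the joint law by $\mu_{G;\beta}$. Given $\phi$, the $\kappa_e$ are independent, with laws proportional to $e^{-\kappa(\nabla_e\phi)^2}\rho_\beta(d\kappa)$. The same construction applies with data $\xi,\zeta$, which we indicate by superscripts.

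We use three kinds of graphs. The \emph{wired} graph, denoted $\Lambda$, has $\Lambda^c$ collapsed to the root and gives $\mu^0_{\Lambda;\beta}$. The \emph{free} graph $\Lambda^{\rm f}_N$ is the subgraph induced by $\Lambda_N$. The \emph{torus} $\T_N$ has side $L=2N+2$.

\subsection{Main results}

A \emph{hierarchy} is a sequence of sets $\Ccal_0,\dots,\Ccal_{K-1}\subset\Z^2$ such that distinct points of $\Ccal_k$ are at distance more than $a_{k+1}/10$. We call the points of $\Ccal_k$ \emph{centres of rank $k$}.

\begin{theorem}\label{thm:sparse}
There are absolute $\kappa_*,c>0$ with the following property. Let $\kappa_0\le\kappa_*$, $R\ge a_3$ and $\Lambda=B(x_0,R/2)$, and let $(\Ccal_k)_{k<K(R)}$ be a hierarchy. Suppose that every $e\in E(\Lambda)$ with $\kappa_e>\kappa_0$ is contained in a ball $B(x,4a_k)$ with $x\in\Ccal_k$. Then
\[
\E_{\Lambda,\kappa}(\phi_{x_0}^2)\ge\frac{c}{\kappa_0}\ln R .
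\]
\end{theorem}

Call $X\subset B(x_0,R)$ \emph{sparse} if there is a hierarchy in $B(x_0,R)$ such that each $*$-connected component of $X$ lies in a ball $B(x,4a_k-1)$ with $x\in\Ccal_k$. Call a random set $X$ \emph{$\varepsilon$-rare} if $\PP(A\subset X)\le\varepsilon^{|A|}$ for every $A$. The following lemma is a version of the argument in \cite{G01,DRS12}, and is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:rare}
There are an absolute $\varepsilon_*>0$ and numbers $\delta_R\to0$ such that, if $X$ is $\varepsilon_*$-rare and $B_1,\dots,B_m$ are disjoint balls of radius $R$, then the probability that none of the sets $X\cap B_j$ is sparse is at most $\delta_R^m$.
\end{lemma}

For the second result, let
\begin{equation}\label{eq:param}
I=\Big[\frac1{8p},\frac1{4p}\Big],\qquad \kappa_0=e^{-1/(16p)}.
\end{equation}
A plaquette is \emph{flat} if its four gradients vanish. It is \emph{weak} if its four edges satisfy $\nabla_e\phi\ne0$ and $\kappa_e\le\kappa_0$. Otherwise it is \emph{bad}.

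\begin{theorem}\label{thm:chess}
There is an absolute $c>0$ such that for $p$ small, $\beta\in I$ and $N$ large, the set of bad plaquettes is $e^{-c/p}$-rare under $\mu_{\T_N;\beta}$. Moreover, for $b\in[\frac18,\frac14]$,
\begin{equation}\label{eq:Flimit}
\lim_{p\to0}p\,\Fsf(b/p)=\max\{0,-\ln(2eb)\}.
\end{equation}
\end{theorem}

\section{Lattice Gaussians and comparison inequalities}\label{sec:comp}

The material of this section follows from \cite{RS17} by arguments of the kind used in \cite{AHPS21}, and we claim no novelty for it.

\subsection{Lattice Gaussians}

Let $Q$ be a positive definite $n\times n$ matrix. For $s\in\R^n$, let $\Theta(s)=\sum_{w\in\Z^n+s}e^{-w\cdot Qw}$, and let $\PP^s$ be the corresponding law on $\Z^n+s$. The main theorem of \cite{RS17} states that
\[
\Theta(s)^2\Theta(t)^2\le\Theta(0)^2\Theta(s+t)\Theta(s-t).
\]
Expanding to second order in $t$ gives the first inequality below. Expanding that inequality to second order in $s$ shows that the joint cumulant of $f\cdot w,f\cdot w,h\cdot w,h\cdot w$ under $\PP^0$ is non-negative, which gives the second:
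\begin{align}
\Var^s(f\cdot w)&\ge\E^0\big((f\cdot w)^2\big),\label{eq:R1}\\
\Cov^0\big((f\cdot w)^2,(h\cdot w)^2\big)&\ge0.\label{eq:R2}
\end{align}
By Poisson summation $\Theta(s)\le\Theta(0)$. Completing the square gives
\begin{equation}\label{eq:GD}
\sum_{w\in\Z^n+s}e^{-w\cdot Qw+f\cdot w}\le e^{f\cdot Q^{-1}f/4}\,\Theta(0).
\end{equation}

\subsection{Monotonicity}

\begin{lemma}\label{lem:mono}
Let $X$ be a linear combination of gradients on $G$.
\begin{enumerate}[label=(\roman*)]
\item $\E_{G,\kappa}(X^2)$ and $\E_{G,\kappa}(e^X)$ decrease in $\kappa$, and $\E_{G,\kappa}(e^{-X^2})$ increases in $\kappa$.
\item $\nu_{G;\beta}$ is positively associated. The conductances of $G$ increase stochastically if one adds edges and vertices, identifies vertices, or increases $\beta$. Under these operations $\mu(X^2)$ decreases and $\mu(e^{-X^2})$ increases. All this remains true when some conductances are frozen at arbitrary values.
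\item For all $\Lambda,\xi,\zeta$, all $i\in\Lambda$ and all $m\in\R$,
\[
\Var_{\mu^{\xi,\zeta}_{\Lambda;\beta}}(\phi_i)\ge\mu^0_{\Lambda;\beta}(\phi_i^2),\qquad
\mu^{\xi,\zeta}_{\Lambda;\beta}(\phi_i=m)\le\mu^0_{\Lambda;\beta}(\phi_i=0).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a positive observable $O$, the derivative $\partial_{\kappa_e}\ln\E_{G,\kappa}(O)$ is the mean of $(\nabla_e\phi)^2$ minus its mean under the law reweighted by $O$. This is non-positive for $O=X^2$ by \eqref{eq:R2}, and for $O=e^X$ by \eqref{eq:R1}. It is non-negative for $O=e^{-X^2}$, because by \eqref{eq:R2} adding $X^2$ to the energy decreases second moments. This proves (i).

By \eqref{eq:R2}, $\partial_{\kappa_e}\partial_{\kappa_{e'}}\ln Z_{G,\kappa}\ge0$, so the FKG inequality applies. A new pendant edge multiplies $Z_{G,\kappa}$ by a constant. A new edge $ij$ of conductance $s$ multiplies it by $\E_{G,\kappa}(e^{-s(\phi_i-\phi_j)^2})$. This is increasing in $\kappa$, also after averaging over $s$. Identification is the limit $s\to\infty$. Increasing $\beta$ by $\gamma$ amounts to doubling each edge, with law $\rho_\gamma$ for the new copy. Together with (i) this gives (ii).

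Given $\kappa$, the field with data $\xi,\zeta$ is the harmonic extension of $\xi$ plus a Gaussian on a coset. So \eqref{eq:R1} bounds its conditional variances from below by those with zero data. It follows that $\partial_{\kappa_e}\ln(Z^{\xi,\zeta}_{\Lambda,\kappa}/Z_{\Lambda,\kappa})\le0$, so $\nu^{\xi,\zeta}_{\Lambda;\beta}$ is dominated by $\nu_{\Lambda;\beta}$. With (i), this gives the first inequality in (iii). For the second, add an edge from $i$ to a boundary vertex of height $m$, and let its conductance grow from $0$ to $\infty$. The ratio of partition functions decreases, which says that $\PP^{\xi,\zeta}_{\Lambda,\kappa}(\phi_i=m)\le\PP_{\Lambda,\kappa}(\phi_i=0)$. The right side is increasing in $\kappa$.
\end{proof}

We record three consequences, valid on any graph.
\begin{itemize}
\item Comparison with a path gives $\mu((\phi_i-\phi_j)^2)\le Cn$ if $i$ and $j$ are joined by $n$ edges.
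\item For $0<r<2$, the moment $\mu(|\nabla_e\phi|^r)$ is at most its value on the graph with one edge. Indeed, $|x|^r$ is a positive mixture of the functions $1-e^{-sx^2}$.
\item We have $\mu((\nabla_e\phi)^4)\le C\mu(\kappa_e^{-2})\le C$, locally uniformly in $\beta$. This follows from \eqref{eq:GD}, comparison with one edge, and \eqref{eq:tail}.
\end{itemize}

Under $\PP_{G,\kappa}$, the law of $X=\phi_i-\phi_j$ is symmetric and log-concave \cite{S05}. To see this, apply the four functions theorem to the configurations with $(\phi_j,\phi_i)=(0,n+1)$ and $(1,n)$; their minimum and maximum both have $X=n$. If $V$ is the variance of $X$, standard properties of log-concave laws give, with absolute constants,
\begin{equation}\label{eq:logconc}
\frac{c}{\sqrt{1+V}}\le\PP_{G,\kappa}(X=0)\le\frac{C}{\sqrt{1+V}},\qquad \E_{G,\kappa}\big(e^{c|X|/\sqrt{1+V}}\big)\le2 .
\end{equation}

Let $V_N=\E_{\Lambda_N,\kappa}(\phi_0^2)$, viewed as a random variable under $\nu_{\Lambda_N;\beta}$. It increases stochastically in $N$.

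\begin{lemma}\label{lem:01}
Either $(V_N)$ is tight, or $V_N\to\infty$ in probability. The second case occurs if and only if $\mu^0_{\Lambda_N;\beta}(\phi_0=0)\to0$.
\end{lemma}

\begin{proof}
The measures $\nu_{\Lambda;\beta}$ decrease in $\Lambda$, and their marginals dominate the one-edge law. So they converge to a translation invariant measure $\nu$ on positive conductances. Let $O,O'\ge0$ be bounded, continuous, local and increasing. If the support of $O'$ is far away, Lemma~\ref{lem:mono}(ii) gives $\nu(O)\nu(O')\le\nu(OO')\le\nu_{\Lambda_n;\beta}(O)\nu(O')$. Hence $\nu$ is ergodic.

By monotonicity, $V_N$ converges in law to $V_\infty=\lim_n\E_{\Lambda_n,\kappa}(\phi_0^2)$ under $\nu$. The event $\{V_\infty=\infty\}$ is translation invariant, since $\E_{\Lambda,\kappa}((\nabla_e\phi)^2)\le1/(2\kappa_e)$. It therefore has probability $0$ or $1$. The last assertion follows from \eqref{eq:logconc}.
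\end{proof}

\subsection{Changes of boundary conditions}

Write $z(\beta)=\sum_{n\in\Z}e^{-\beta|n|^p}$, and let $Z_{G;\beta}$ be the $p$-SOS partition function of $G$. Then
\begin{equation}\label{eq:Z}
Z^0_{\Lambda_N;\beta}\le Z_{\T_N;\beta}\le z(\beta)^{CN}Z_{\Lambda^{\rm f}_N;\beta}\le e^{CN^{1+p}}Z^0_{\Lambda_N;\beta}.
\end{equation}
The first inequality restricts to configurations that are constant on one row and one column. The second drops edges. The third is Jensen's inequality for the boundary terms, together with the path bound above.

The limit $\Fsf$ exists by supermultiplicativity of the wired partition function, and it is convex. By \eqref{eq:Z} it is the same for all three graphs. At a point of differentiability, the energy per site therefore converges to $-\Fsf'(\beta)$, in mean and in probability, on all three graphs.

For any event $A$ determined by the gradients and conductances on edges inside $\Lambda_N$,
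\begin{equation}\label{eq:RN}
\mu^{\xi^N}_{\Lambda_N;\beta}(A)\le e^{CN^{1+p}}\mu^0_{\Lambda_N;\beta}(A),\qquad
\mu^0_{\Lambda_N;\beta}(A)\le e^{CN^{1+p}}\mu_{\T_N;\beta}(A).
\end{equation}
The first bound holds because $|H_{\xi^N}-H_0|\le CN^{1+p}$ by subadditivity. The second follows from \eqref{eq:Z}.

\section{Delocalization by error correction}\label{sec:dec}

In this section we prove Theorem~\ref{thm:sparse}. We take $a$ large first, and then $\kappa_*$ small. The constants $C$ do not depend on these choices.

By Lemma~\ref{lem:mono}(i) we may replace $\kappa_e$ by $\max(\kappa_e,\kappa_0)$. We set $\kappa_e=\kappa_0$ outside $E(\Lambda)$, and call $e$ \emph{strong} if $\kappa_e>\kappa_0$. Put
\[
S_k=\bigcup_{j\ge k}\ \bigcup_{x\in\Ccal_j}B(x,4a_j),
\]
so that $S_K=\varnothing$. A finitely supported function $F$ is \emph{$k$-admissible} if it is constant on $B(x,a_j^{6/5})$ for all $x\in\Ccal_j$ with $j<k$, and every edge with $\nabla_eF\ne0$ is at distance more than $a_k$ from $S_k$. In particular, its gradient vanishes on strong edges.

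\subsection{Test functions}

Let $d_k$ be the path pseudometric in which an edge has length $0$ if it lies in some $B(x,a_j^{6/5})$ with $x\in\Ccal_j$, $j<k$, and length $1$ otherwise.

\begin{claim}\label{cl:metric}
We have $\frac12(|x-y|-a_k)\le d_k(x,y)\le2|x-y|$.
\end{claim}

\begin{proof}
The upper bound is clear. Suppose that $d_k(x,y)\ge\lambda_k(|x-y|-a_k)$, as is the case for $k=0$ with $\lambda_0=1$. Let $b=\lfloor a_{k+1}/100\rfloor$. Cut a path from $x$ to $y$ into pieces, each stopped on reaching distance $b$ from its starting point. There are at least $(|x-y|-b)/b$ complete pieces.

A piece meets at most one ball $B(x',a_k^{6/5})$ with $x'\in\Ccal_k$. Discard the part between its first and last visit to that ball. What remains has $d_{k+1}$-length at least $\lambda_k(b-2a_k^{6/5}-2a_k)$. So we may take $\lambda_{k+1}=\lambda_k(1-Ca_k^{-3/10})$, and all $\lambda_k$ are at least $\frac12$.
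\end{proof}

At level $k$ and for $s\ge a_k$, define
\[
F_{x,s}(y)=\min\big\{1,\big(3-d_k(x,y)/s\big)_+\big\}.
\]
It equals $1$ on $B(x,s)$, vanishes outside $B(x,7s)$, and has $\|\nabla F_{x,s}\|^2\le C$. It satisfies the first condition for $k$-admissibility. Define also
\[
\sigma(y)=\Big(\ln\frac{R/10}{\max\{d_K(x_0,y),a_K\}}\Big)_+ .
\]
This function is $K$-admissible and supported in $B(x_0,R/4)$. By Claim~\ref{cl:metric},
\begin{equation}\label{eq:sigma}
\sigma(x_0)\ge\tfrac12\ln R,\qquad\|\nabla\sigma\|^2\le C\ln R .
\end{equation}

\subsection{Reduction to a reconstruction problem}

Let $\eta_e$ be independent centred Gaussians of variance $\kappa_e/(2\pi^2)$. Define the field $Y$ by $Y\cdot F=\sum_e\eta_e\nabla_eF$.

\begin{lemma}\label{lem:decode}
There is a function $\widehat S$ of $(Y_i\bmod1)_{i\in\Lambda}$ such that
\[
\E\big((Y\cdot\sigma-\widehat S)^2\big)\le C\kappa_0^{3/2}\|\nabla\sigma\|^2 .
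\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}, given Lemma~\ref{lem:decode}]
Let $Q$ be the Dirichlet Laplacian on $\Lambda$ with conductances $\kappa$. Let $q\in\Z^\Lambda$ have weight $e^{-\pi^2q\cdot Q^{-1}q}$. Poisson summation gives
\[
\Cov(\phi)=\tfrac12Q^{-1/2}(\mathrm{Id}-A)Q^{-1/2},\qquad A=2\pi^2Q^{-1/2}\Cov(q)Q^{-1/2},
\]
so that $0\le A\le \mathrm{Id}$.

The restriction of $Y$ to $\Lambda$ has density proportional to $e^{-\pi^2y\cdot Q^{-1}y}$. Given its value modulo $1$, it is a Gaussian with this weight on a coset of $\Z^\Lambda$. By \eqref{eq:R1},
\[
\E\big((q\cdot\sigma)^2\big)\le\E\Var\big(Y\cdot\sigma\,\big|\,(Y_i\bmod 1)_{i\in\Lambda}\big)\le\E\big((Y\cdot\sigma-\widehat S)^2\big).
\]

Put $v=Q^{1/2}\sigma$ and $w=Q^{-1/2}\delta_{x_0}$. Then $v\cdot v=\kappa_0\|\nabla\sigma\|^2$, and the lemma gives $v\cdot Av\le C\kappa_0^{1/2}\,v\cdot v$. Also $w\cdot v=\sigma(x_0)$, and $w\cdot w\le C\kappa_0^{-1}\ln R$ because all conductances are at least $\kappa_0$. By Cauchy--Schwarz and \eqref{eq:sigma}, $|w\cdot Av|\le C\kappa_0^{1/4}\ln R\le\frac14\ln R$. Hence
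\[
2\E_{\Lambda,\kappa}(\phi_{x_0}^2)=w\cdot(\mathrm{Id}-A)w\ge\frac{(w\cdot v-w\cdot Av)^2}{v\cdot v}\ge\frac{c\ln R}{\kappa_0}.\qedhere
\]
\end{proof}

\subsection{The decoder}

Let $[t]$ be the integer nearest to $t$, with ties broken towards zero. Define $\widetilde Y$ like $Y$, but from the variables $\eta_e-[\eta_e]$. Then $\widetilde Y=Y$ modulo $1$ and $|\widetilde Y|\le2$. We construct decompositions
\begin{equation}\label{eq:decomp}
\widetilde Y=\widehat Y_k+m_k+\sum_{i<k}D_i,\qquad 0\le k\le K .
\end{equation}
The estimate $\widehat Y_k$ is a function of $Y\bmod1$. The integer-valued fields $m_k$ and $D_i$ are not observed, and serve only in the analysis. We start with $m_0=[\widetilde Y]$ and $\widehat Y_0=\widetilde Y-m_0$.

Fix a level $k$. Write $s_j=a_k^{1+j/10}$ for $0\le j\le4$, and let $n$ be an odd integer in $[20\theta_k,22\theta_k]$. For $j\le2$, the \emph{reader} $(x,j)$ applied to a field $W$ returns
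\[
\Rd(W;x,j)=\operatorname{median}\big\{[W\cdot F_{x,100^ls_j}]:\ 1\le l\le n\big\}.
\]
Its $n$ test functions equal $1$ on $B(x,100s_j)$. Since $a$ is large, they vanish outside $B(x,s_{j+1}/100)$.

To \emph{transfer $r$ at $x$} means to subtract $r\delta_x$ from $\widehat Y$ and add it to $m$. Starting from $(\widehat Y,m)=(\widehat Y_k,m_k)$, we perform three steps, each simultaneously at all sites.
\begin{enumerate}[label=(\Alph*)]
\item Call $x$ an \emph{alarm} if $\Rd(\widehat Y;x,0)\ne0$. At each alarm $x$ that is lexicographically first among the alarms in $B(x,s_1)$, transfer $\Rd(\widehat Y;x,1)$.
\item At each $x\in\Ccal_k$, transfer $\Rd(\widehat Y;x,2)$. Call the resulting fields $\widehat Y_{k+1}$ and $m_k'$.
\item Link two points of $\supp m'_k$ if their distance is at most $s_3$. Let $D_k$ be the restriction of $m_k'$ to those components that have diameter at most $3s_3$ and are \emph{neutral}, meaning that $m_k'$ sums to zero on them. Put $m_{k+1}=m'_k-D_k$.
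\end{enumerate}

Three properties follow by induction.
\begin{itemize}
\item All these fields are odd functions of $\eta$.
\item The values at $y$ of $\widehat Y_k$, $m_k$ and $D_{k-1}$, and the component of $D_{k-1}$ containing $y$, depend only on $\eta$ in $B(y,a_k/10)$. The value $\widehat Y_k(y)$ depends only on $Y\bmod1$ in that ball.
\item All fields at level $k$ are bounded by $a_k^C$. Indeed, steps (A) and (B) multiply $1+\sup|\widehat Y|$ by at most $a_k^6$, and $\prod_{j<k}a_j^6\le a_k^{12}$.
\end{itemize}

\subsection{Error estimates}

Let $\varepsilon_k=\kappa_0^{2\theta_k}$, so that $\varepsilon_{k+1}=\varepsilon_k^{3/2}$. For any fixed $C$ and for $\kappa_*$ small,
\begin{equation}\label{eq:sum}
a_k^C\varepsilon_k^2\le\varepsilon_{k+1},\qquad\sum_{k\ge0}(a_k^C\varepsilon_k)^{1/2}\le\kappa_0^{3/4}.
\end{equation}

\begin{claim}\label{cl:ind}
For $0\le k\le K$ the following statements hold.
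\begin{itemize}[leftmargin=3em]
\item[$(\mathrm P_k)$] If $\dist(y,S_k)>a_k$, then $\PP(m_k(y)\ne0)\le\varepsilon_k$.
\item[$(\mathrm V_k)$] If $F$ is $k$-admissible, then $\E\big((\sum_{i<k}D_i\cdot F)^2\big)\le\kappa_0^{3/2}\|\nabla F\|^2$.
\end{itemize}
\end{claim}

\begin{proof}
$(\mathrm V_0)$ is trivial. If $m_0(y)\ne0$, then $|\eta_e|\ge\frac18$ on an edge at $y$. For $y$ as in $(\mathrm P_0)$ this has probability at most $Ce^{-c/\kappa_0}\le\varepsilon_0$. Assume now both statements at all levels up to $k$.

\medskip\noindent\textbf{Step 1: the readers are accurate.}
The quantity
\[
\mathcal N(F)=(\widehat Y+m)\cdot F=\widetilde Y\cdot F-\sum_{i<k}D_i\cdot F
\]
is unchanged by the transfers at level $k$. Call a reader \emph{admissible} if its test functions are $k$-admissible. Call it \emph{accurate} if at most $n/4$ of them have $|\mathcal N(F)|\ge\frac12$.

For an admissible reader, $(\mathrm V_k)$ gives $\E(\mathcal N(F)^2)\le C\kappa_0$ for each of its test functions. The components of each $D_i$ are neutral, so $\mathcal N(F)$ depends only on $\eta$ within distance $a_k$ of the edges with $\nabla_eF\neq0$. These regions are disjoint for the $n$ test functions. By Chebyshev's inequality and independence, an admissible reader is inaccurate with probability at most
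\begin{equation}\label{eq:acc}
2^n(C\kappa_0)^{n/4}\le\varepsilon_k^2 .
\end{equation}
The same bound holds at every lower level.

Note that $\widehat Y\cdot F=\mathcal N(F)-m\cdot F$. So if $m\cdot F$ equals the same integer $r$ for all test functions of an accurate reader, with at most one exception, then the reader returns $-r$.

\medskip\noindent\textbf{Step 2: proof of $(\mathrm P_{k+1})$.}
Let $\dist(y,S_{k+1})>a_{k+1}$. The ball $B(y,2s_4)$ contains at most one centre $x_*$ of rank $k$, and $(\mathrm P_k)$ applies at every point of $B(y,s_4)\setminus B(x_*,5a_k)$. By locality, \eqref{eq:acc} and \eqref{eq:sum}, the following two statements hold outside an event of probability $a_k^C\varepsilon_k^2\le\varepsilon_{k+1}$.
\begin{itemize}
\item There is a point $z$ with $\supp m_k\cap B(y,s_4)\subset B(z,2a_k)\cup B(x_*,5a_k)$.
\item Every admissible reader centred in $B(y,s_4/2)$ is accurate.
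\end{itemize}
We show that they imply $m_{k+1}(y)=0$. If $x_*$ does not exist, regard it as infinitely far away.

Every alarm in $B(y,s_4/2)$ is within distance $s_1/50$ of $z$ or $x_*$. So inside this ball, throughout steps (A) and (B), the field $m$ is supported in the two \emph{groups} $B(z,s_1/10)$ and $B(x_*,s_1/10)$. We may assume that $m'_k(y)\ne0$, so that $y$ belongs to one of them.

Suppose first that $|z-x_*|\le s_2$. The reader $(x_*,2)$ is admissible, and its test functions equal $1$ on both groups. So step (B) makes the union of the groups neutral. The support of $m_k'$ in this union is a single component, and step (C) erases it.

Suppose next that $|z-x_*|>s_2$. If $z\in B(y,s_4/4)$, then step (A) makes the group of $z$ neutral. Indeed, let $r$ be its total charge. If $r\ne0$, then $z$ is an alarm. If the group contains any alarm, exactly one of its alarms performs a transfer, and the amount transferred is $-r$.

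If $x_*\in B(y,s_4/8)$, then step (B) makes the group of $x_*$ neutral. Indeed, the group of $z$ is either out of range of the reader $(x_*,2)$ or already neutral. In the latter case, at most one test function is non-constant on it.

The component of $y$ is made of one or both groups, lies in $B(y,s_4/8)$, and has diameter at most $2s_3$. So it is neutral, and step (C) erases it.

\medskip\noindent\textbf{Step 3: proof of $(\mathrm V_{k+1})$.}
Let $F$ be $(k+1)$-admissible and let $i\le k$. In this step the radii $s_j$ are those of level $i$. Write $D_i\cdot F=\sum_yU_y$, where $U_y$ is the contribution of the component whose lexicographically first point is $y$.

We claim that a component with non-zero contribution contains a point $y'$ with $\dist(y',S_i)>s_1$. Suppose that it does not. If one of its points is within $s_1$ of a ball $B(x,4a_j)$ with $x\in\Ccal_j$ and $j>i$, then the component lies in $B(x,4a_j+a_{i+1})$. Otherwise, since the points of $\Ccal_i$ are far apart, it lies in $B(x,4a_i+s_1)$ for a single $x\in\Ccal_i$. By admissibility, $F$ is constant on that ball in both cases. The component is neutral, so it contributes zero.

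For such a point $y'$, the event $m_i'(y')\ne0$ requires that $m_i$ does not vanish on $B(y',s_1/100)$, or that the admissible reader $(y',0)$ is inaccurate. By $(\mathrm P_i)$ and \eqref{eq:acc}, $\PP(U_y\ne0)\le a_i^C\varepsilon_i$. Neutrality also gives
\[
U_y^2\le a_i^C\sum_{e\subset B(y,3s_3)}(\nabla_eF)^2 .
\]
The $U_y$ are odd in $\eta$, hence centred, and they are independent at distances above $a_{i+1}$. Therefore $\E((D_i\cdot F)^2)\le a_i^C\varepsilon_i\|\nabla F\|^2$. The triangle inequality in $L^2$ and \eqref{eq:sum} finish the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decode}]
Take $\widehat S=\widehat Y_K\cdot\sigma$, which uses only observations in $\Lambda$. By \eqref{eq:decomp},
\[
Y\cdot\sigma-\widehat S=\sum_e[\eta_e]\nabla_e\sigma+m_K\cdot\sigma+\sum_{i<K}D_i\cdot\sigma .
\]
The first term involves no strong edge, so its second moment is at most $Ce^{-c/\kappa_0}\|\nabla\sigma\|^2$. The second moment of the second term is at most $a_K^C\varepsilon_K\|\nabla\sigma\|^2$, by $(\mathrm P_K)$ and $R\le a_K^4$. The third term is controlled by $(\mathrm V_K)$.
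\end{proof}

\section{Flat and weak plaquettes}\label{sec:chess}

In this section we prove Theorem~\ref{thm:chess}. Let $p\le\frac14$ and $\beta\in I$.

\subsection{Energy and entropy}

Since $t\ge32\ln t$ for $t\ge170$, we have
\begin{equation}\label{eq:poly}
e^{-\beta|n|^p}\le|n|^{-4}\qquad\text{when }|n|^p\ge170 .
\end{equation}
Define
\[
y_*=\max_{M\in\{1,2,\dots\}}Me^{-2\beta(M-1)^p}\ge1,\qquad y=\sum_{n\in\Z}e^{-2(1-p)\beta|n|^p}\ge 1 .
\]
Restricting the heights to $\{0,\dots,M-1\}$ shows that $Z_{\T_N;\beta}\ge y_*^{L^2}/M_*$, where $M_*$ is a maximizer. The definition of $y_*$ gives $e^{-2\beta|n|^p}\le y_*/(|n|+1)$. Using this for $|n|^p\le170$, and \eqref{eq:poly} for larger $n$, we get
\begin{equation}\label{eq:y}
y\le Cy_*/p .
\end{equation}

Write $H$ for the total energy on the torus, and $H_T=\sum_{e\in T}|\nabla_e\phi|^p$. Call $T$ a \emph{frame} if it has $L^2$ edges and becomes connected and spanning after the addition of one row or column $T'$. The gradients on $T\cup T'$ determine $\phi$. If $H\ge2H_T+\Gamma$, then
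\[
e^{-\beta H}\le e^{-(1-p)\beta\Gamma}\,e^{-2(1-p)\beta H_T}\,e^{-p\beta H_{T'\setminus T}} .
\]
So the total weight of the configurations with $H\ge2H_T+\Gamma$ is at most
\begin{equation}\label{eq:frame}
e^{-(1-p)\beta\Gamma}\,z(p\beta)^L\,y^{L^2}.
\end{equation}
If the gradient on an edge of $T$ is restricted, the corresponding factor $y$ may be replaced by the restricted sum.

The horizontal edges form a frame, and so do the vertical edges. One of the two has $H\ge2H_T$. Hence $\ln y_*\le\Fsf(\beta)\le\ln y$. For $\beta=b/p$, substituting $M-1=e^{s/p}$ gives
\[
\lim_{p\to0}p\ln y_*=\max\Big\{0,\ \sup_{s\ge0}(s-2be^s)\Big\}=\max\{0,-\ln(2eb)\}.
\]
With \eqref{eq:y}, this proves \eqref{eq:Flimit}.

\subsection{The chessboard estimate}

The torus measure is reflection positive with respect to lines of vertices. Indeed, given the heights on the two reflection lines up to a common constant, the two halves are independent and have mirror-image laws. The chessboard estimate \cite{FILS78,BK07} therefore applies. It says that the probability of a family of events on distinct plaquettes is at most the product of their norms. The \emph{norm} of an event is the $L^2$-th root of the probability that all its reflected copies occur.

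Let $t_1\le t_2\le t_3\le t_4$ be the absolute gradients around a plaquette. Call the plaquette \emph{irregular} if
\[
\text{(a) }\ t_1=0<t_4,\qquad\text{or}\qquad\text{(b) }\ 1\le t_1\le e^{\beta}.
\]
We split this event into $48$ events, by fixing the case and the ordering of the four sides.

Reflections preserve four classes of $L^2/2$ edges each: even rows, odd rows, even columns and odd columns. Every plaquette has one side in each class. If all reflected copies of one of the $48$ events occur, the classes are ordered in the same way in every plaquette. Numbering them accordingly, their energies satisfy $X_1\le X_2\le X_3\le X_4$.

\begin{claim}
There is a list of at most four frames, depending only on the ordering and each containing class $1$, one of which satisfies $H\ge2H_T+(X_4-X_1)$.
\end{claim}

\begin{proof}
It suffices to achieve $H_T\le X_1+\frac12(X_2+X_3)$. If classes $1$ and $2$ are parallel, take their union.

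Otherwise we may assume that class $1$ consists of the even rows and class $2$ of the even columns. Join all vertices in an even column and an odd row to their upper neighbours, or all of them to their lower neighbours. These two options partition class $2$. Likewise, each vertex with two odd coordinates has two edges of class $3$. Choosing the same one of the two at all such vertices gives two options, which partition class $3$. Take class $1$ and the cheaper option in each case. This gives $L^2$ edges that connect every vertex to an even row, so it is a frame.
\end{proof}

In case (a) we have $X_4-X_1\ge L^2/2$. In case (b), the factor in \eqref{eq:frame} for each edge of class $1$ is at most $2e^{\beta}e^{-2(1-p)\beta}\le2e^{-\beta/2}$. In both cases the total weight is at most
\[
4z(p\beta)^L\,(2e^{-\beta/2})^{L^2/2}\,y^{L^2}.
\]
Divide by $Z_{\T_N;\beta}$ and use \eqref{eq:y}. For large $L$, each of the $48$ events has norm at most $Cp^{-1}e^{-\beta/4}$. So the irregular plaquettes are $\varepsilon_1$-rare, with $\varepsilon_1=Cp^{-1}e^{-1/(32p)}$.

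A bad plaquette that is not irregular has a side with $|\nabla_e\phi|>e^\beta$ and $\kappa_e>\kappa_0$. Given $\phi$, the mean of $\kappa_e$ on such an edge is $\frac12p\beta|\nabla_e\phi|^{p-2}\le e^{-\beta}\le\kappa_0^2$. So $\kappa_e>\kappa_0$ has conditional probability at most $\kappa_0$, independently over edges. Each edge borders two plaquettes. Summing over which of the given plaquettes are irregular, we find that the bad plaquettes are $(\varepsilon_1+4\kappa_0^{1/2})$-rare. This proves Theorem~\ref{thm:chess}.\qed

\section{\texorpdfstring{Proof of the results for the $p$-SOS model}{Proof of the results for the p-SOS model}}\label{sec:proofs}

\subsection{The first-order transition}\label{sub:first}

Let $p$ be small, let $\beta\in I$, and let $\varepsilon=e^{-c/p}$ be as in Theorem~\ref{thm:chess}. Comparison with one edge and \eqref{eq:poly} give, on any graph,
\begin{equation}\label{eq:2p}
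\mu(|\nabla_e\phi|^{2p})\le C.
\end{equation}

Suppose that the bad plaquettes in $B=B(x_0,R)$ form a sparse set. The \emph{hull} of one of its $*$-connected components is the union of that component and the plaquettes it separates from infinity. The \emph{sea} is the set of plaquettes of $B(x_0,R-2a_K)$ outside all hulls. Each hull lies in a ball $B(x,4a_k-1)$ with $x\in\Ccal_k$. So the sea misses a fraction of $B$ that is at most
\[
C\sum_k(a_k/a_{k+1})^2+Ca_K/R\le C/a .
\]

The exterior boundary of a finite $*$-connected set is connected, and the components have diameter at most $a_K$. So any two plaquettes of the sea are joined in $B$ by a chain of edge-adjacent plaquettes that are not bad. A flat plaquette and a weak plaquette cannot share an edge. Hence either the whole sea is weak, or it is flat and lies at a single height. We call $B$ \emph{weak} or \emph{flat} accordingly. In a weak ball the hypothesis of Theorem~\ref{thm:sparse} holds.

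\begin{claim}\label{cl:rough}
If $\Fsf$ is differentiable at $\beta\in I$ and $-\Fsf'(\beta)\ge1$, then for all large $N$ we have $V_N\ge c\kappa_0^{-1}\ln N$ with probability at least $c$.
\end{claim}

\begin{proof}
Cover all but a vanishing fraction of $\Lambda_N$ by $m\asymp N^{9/5}$ disjoint balls of radius $R=\lfloor N^{1/10}\rfloor$. By Theorem~\ref{thm:chess} and Lemma~\ref{lem:rare}, the probability on the torus that more than $m/a$ of them fail to be sparse is at most $2^m\delta_R^{m/a}\le e^{-m}$. By \eqref{eq:RN}, this probability also tends to zero under $\mu^0_{\Lambda_N;\beta}$.

Under $\mu^0_{\Lambda_N;\beta}$, the mean energy per edge is at least $\frac12-o(1)$. By \eqref{eq:2p} and Cauchy--Schwarz, the expected fraction of edges with $\nabla_e\phi\ne0$ is at least an absolute constant that does not depend on $a$. Flat balls and non-sparse balls account for a fraction of at most $C/a+o(1)$. Since $a$ is large, one of the balls, say $B(x_0,R)$, is weak with probability at least $c$.

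On that event, Theorem~\ref{thm:sparse} and Lemma~\ref{lem:mono}(i) give $\E_{\Lambda_N,\kappa}(\phi_{x_0}^2)\ge c\kappa_0^{-1}\ln N$. The left side is stochastically dominated by $V_{2N}$.
\end{proof}

\begin{claim}\label{cl:flat}
If $\Fsf$ is differentiable at $\beta\in I$ and $-\Fsf'(\beta)<1$, then for all $n$,
\[
\mu^0_{\Lambda_n;\beta}(\phi_0^2)\le C_p,\qquad\mu^0_{\Lambda_n;\beta}(\phi_0=0)\ge1-C\varepsilon .
\]
\end{claim}

\begin{proof}
Work on $\T_N$ with $B=B(0,N)$. If $B$ is weak, then $H\ge\frac32L^2$, which has probability tending to zero. By Lemma~\ref{lem:rare}, the event $\mathcal G$ that $B$ is flat therefore has probability tending to one.

Fix $x\notin\Lambda_n$. On $\mathcal G$, for $i\in\{0,x\}$, let $r_i$ be the distance from $i$ to the corners of the plaquettes of the sea. If $r_i\ge r\ge1$, then the plaquette $i$ lies in the hull of a component with at least $\max(1,r-1)$ elements. Counting $*$-connected sets gives
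\[
\mu_{\T_N;\beta}(\mathcal G,\ r_i\ge r)\le(C\varepsilon)^{\max(1,r-1)}.
\]
On $\mathcal G$ we have $|\phi_0-\phi_x|\le\sum_{i\in\{0,x\}}\sum_{e\subset B(i,r_i)}|\nabla_e\phi|$. By Cauchy--Schwarz and the fourth moment bound on gradients,
\[
\mu_{\T_N;\beta}\big((\phi_0-\phi_x)^2\mathbf 1_{\mathcal G}\big)\le C_p,\qquad
\mu_{\T_N;\beta}(\mathcal G,\ \phi_0\ne\phi_x)\le C\varepsilon .
\]
Now identify all vertices outside $\Lambda_n$, apply Lemma~\ref{lem:mono}(ii), and let $N\to\infty$. For every $s>0$ this yields
\[
\mu^0_{\Lambda_n;\beta}\big(1-e^{-s\phi_0^2}\big)\le\min(C_ps,\,C\varepsilon).
\]
Letting $s\to0$ and $s\to\infty$ gives the two bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
By \eqref{eq:Flimit} and convexity, the one-sided derivatives $-\Fsf'(b/p\,\pm)$ tend to $1/b>1$ for $\frac18<b<\frac1{2e}$, and to $0$ for $\frac1{2e}<b<\frac14$. Points of differentiability are dense. So the two claims and Lemma~\ref{lem:01} give $p\bR\to1/(2e)$. In particular, $\bR$ is an interior point of $I$.

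Let $\beta'\in I$ be a point of differentiability. If $\beta'<\bR$, the conclusion of Claim~\ref{cl:flat} is false, so Claim~\ref{cl:rough} applies. If $\beta'>\bR$, then $(V_N)$ is tight, so Claim~\ref{cl:flat} applies.

For (i), choose such a $\beta'$ in $(\beta,\bR)$. By Lemma~\ref{lem:mono}, the variance is at least $\mu^0_{\Lambda_N;\beta'}(\phi_0^2)\ge c\kappa_0^{-1}\ln N$. For (ii), let $\beta'\downarrow\bR$ at fixed $N$, and then use monotonicity in $\beta$.

For (iii), we have just seen that $-\Fsf'(\bR-)\ge1$. For $\beta'>\bR$, part (ii) and monotonicity in the domain show that each gradient is non-zero with probability at most $C\varepsilon$. By \eqref{eq:2p}, $-\Fsf'(\beta')\le C\sqrt\varepsilon\le\frac12$.
\end{proof}

\subsection{The roughening point does not depend on the tilt}

We now prove Theorem~\ref{thm:tilt}, for any $0<p<1$.

\medskip\noindent\textbf{The bound $\bR>0$.}
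Since $Z_{\Lambda,\kappa}$ decreases in $\kappa$, the measure $\nu_{\Lambda;\beta}$ is dominated by the product of the $\rho_\beta$. For small $\beta$, the plaquettes having a side with $\kappa_e>\kappa_*$ are therefore $\varepsilon_*$-rare. Lemma~\ref{lem:rare} and Theorem~\ref{thm:sparse} show that $V_N\to\infty$ in probability.

\medskip\noindent\textbf{The bound $\bR<\infty$.}
This is the usual Peierls argument. Call a component of the set of dual edges with non-zero gradient a \emph{wall}. Then $\phi$ is a sum of functions $\psi$ with one wall each. Changing the sign of one $\psi$ preserves the measure, and removing it lowers the energy by $H_0(\psi)$. A wall with $n$ edges surrounding the origin can be chosen in at most $C^n$ ways, and $|\psi_0|\le\prod_e2|\nabla_e\psi|$ with the product over the wall. So, with an absolute $C$,
\[
\mu^0_{\Lambda_N;\beta}(\phi_0^2)\le\sum_\psi\psi_0^2e^{-\beta H_0(\psi)}\le\sum_{n\ge4}\Big(C\sum_{l\ne0}l^2e^{-\beta|l|^p}\Big)^n .
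\]
This is finite for large $\beta$.

\medskip\noindent\textbf{Proof of (i).}
Condition on the heights outside $B(i,|x|-1)$. If this ball lies in $\Lambda_N$, Lemma~\ref{lem:mono}(iii) bounds the $i$-th term of $\pi_N(x,k)$ by $(2k+1)\mu^0_{\Lambda_{|x|-1};\beta}(\phi_0=0)$. This tends to zero as $|x|\to\infty$.

\medskip\noindent\textbf{Proof of (ii).}
We first show that localization survives free boundary conditions.

\begin{claim}\label{cl:free}
Let $\beta>\bR$ and $\delta>0$. There is $w\ge1$ such that for every $x$ there are $R$ and $i,i+x\in\Lambda_R$ with
\[
\nu_{\Lambda_R^{\rm f};\beta}\Big(\E_{\Lambda^{\rm f}_R,\kappa}\big((\phi_{i+x}-\phi_i)^2\big)>w\Big)\le\delta .
\]
\end{claim}

\begin{proof}
By monotonicity we may decrease $\beta$ slightly and assume that $\Fsf$ is differentiable at $\beta$. Consider the laws of $(\nabla_e\phi)^2$, for a uniformly chosen edge $e$ inside $\Lambda_R$, under the free and wired measures. Their Laplace transforms are ordered, by Lemma~\ref{lem:mono}(ii). The integral of the difference against $s^{-1-p/2}ds$ is a multiple of the difference of the mean energies, so it tends to zero as $R\to\infty$. Hence the two laws have the same limit along any subsequence where both converge. By the fourth moment bound, the difference of their means tends to zero.

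Couple the conductances so that the free ones are the smaller. Then the free conditional covariance matrix of the gradients, minus the wired one, is positive semidefinite. We have just shown that its expected trace is $o(R^2)$. Evaluate it on a path from $i$ to $i+x$. For fixed $x$ and large $R$, there is thus an $i$ for which the two conditional variances of $\phi_{i+x}-\phi_i$ differ by at most $\delta/2$ in mean.

The wired variance is at most $2\E_{\Lambda_R,\kappa}(\phi_i^2+\phi_{i+x}^2)$. By Lemma~\ref{lem:01} this is tight, uniformly in $i$, $x$ and $R$. The claim follows.
\end{proof}

Fix $\delta$ and $x$. Cover all but $O(N)$ sites of $\Lambda_N$ by $m\asymp N^2$ disjoint translates of $\Lambda_R$. Let $X_l$ be the height difference given by Claim~\ref{cl:free} in the $l$-th box. Call the box \emph{good} if the free conditional variance of $X_l$ is at most $w$.

Goodness is an increasing event. Under $\nu_{\Lambda_N;\beta}$, the conductances in one box dominate the free ones, conditionally on all the others. So outside an event of probability $e^{-cm}$, at most $2\delta m$ boxes are not good.

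Given $\kappa$, lowering the conductances between the boxes increases Laplace transforms. So by \eqref{eq:logconc}, for any choice of signs,
\[
\E_{\Lambda_N,\kappa}\exp\Big(\frac c{\sqrt w}\sum_{l\text{ good}}\pm X_l\Big)\le2^m .
\]
Summing over the signs, we find that $\sum_{l\text{ good}}|X_l|\le C\sqrt w\,m$ outside an event of probability $e^{-m}$.

Consequently, under $\mu^0_{\Lambda_N;\beta}$, the fraction of boxes with $|X_l|>k$ exceeds $2\delta+C\sqrt w/k$ with probability at most $e^{-c'N^2}$. By \eqref{eq:RN}, and since $1+p<2$, this probability also tends to zero with boundary data $\xi^N$. Averaging over the translates of the tiling gives
\[
\liminf_N\pi_N(x,k)\ge1-2\delta-C\sqrt w/k .
\]
As $C$ and $w$ do not depend on $x$, this proves (ii).\qed

\subsection{Cliffs}

We finally prove Theorem~\ref{thm:ldp}.

\medskip\noindent\textbf{The rate function.}
Summing jumps along lines and using subadditivity gives, for step functions,
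\[
\int_{\Omega\cap(\Omega-he_j)}|v(x+he_j)-v(x)|^p\,dx\le|h|\,\Ecal_0(v),\qquad\int_\Omega|v|^p\le C(1+\Ecal_0(v)).
\]
By Fatou's lemma, the same bounds hold for every $v$ with $\Ecal$ in place of $\Ecal_0$. The first shows that the $p$-th powers of the difference quotients have integral at most $|h|^{1-p}\Ecal(v)$, which tends to zero. It also shows that, on a sublevel set of $\Ecal$, the truncations of $v$ at any fixed height are bounded in $BV$. With the second bound, the sublevel sets are compact.

Let $Z_N(A)$ be the partition function with data $\xi^N$, restricted to $\phi^N\in A$ and divided by $Z^0_{\Lambda_N;\beta}$. It remains to prove the two large deviation bounds for $Z_N$ with rate $\beta\Ecal$. The theorem then follows by normalization.

\medskip\noindent\textbf{Lower bound.}
Let $A$ be open and let $v\in A$ be a step function. Let $\psi_i=\lfloor Nv(x_i)\rfloor$, where $x_i$ is the centre of the square with index $i$. Then $H_{\xi^N}(\psi)=N^{1+p}(\Ecal_0(v)+o(1))$, and
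\[
H_{\xi^N}(\phi+\psi)\le H_0(\phi)+H_{\xi^N}(\psi).
\]
Under $\mu^0_{\Lambda_N;\beta}$ we have $\phi^N\to0$ in probability, since the second moment of each $\phi_i$ is at most $CN$. Hence $Z_N(A)\ge\exp(-\beta N^{1+p}(\Ecal_0(v)+o(1)))$.

\medskip\noindent\textbf{Upper bound.}
Let $A$ be closed. Fix $\delta\in(0,\frac12)$ and $M<\infty$, and set $\tau=N^{-(1-p)/2}$. Configurations with a gradient larger than $N^{3/p}$ contribute at most $e^{-cN^3}$. So we may assume that all heights are bounded by $N^C$.

In the conductance representation, let $J=\{e:\kappa_e\le\tau\}$. By \eqref{eq:tail}, integrating over $\kappa_e$ for an edge $e\in J$ gives at most
\begin{equation}\label{eq:J}
\min\big\{e^{-\beta|\nabla_e\phi|^p},\,\rho_\beta((0,\tau])\big\}\le e^{-(1-\delta)\beta|\nabla_e\phi|^p}\,e^{-\delta N^c}.
\end{equation}

Fix $J$, the heights at the endpoints of its edges, and the conductances off $J$. Let $\Lambda'$ be the set of remaining sites, and let $Q$ be the weighted Dirichlet Laplacian on $\Lambda'$. Let $h$ be the harmonic extension of the fixed heights and of $\xi^N$. With $\chi=\phi-h$, which ranges over a coset of $\Z^{\Lambda'}$,
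\[
\sum_{e\notin J}\kappa_e(\nabla_e\phi)^2\ge\tau\sum_{e\notin J}(\nabla_eh)^2+\chi\cdot Q\chi .
\]
So the weight of $\phi$ is at most $e^{-\delta N^c|J|}\,e^{-W(h)}\,e^{-\chi\cdot Q\chi}$, where
\[
W(h)=(1-\delta)\beta\sum_{e\in J}|\nabla_eh|^p+\tau\sum_{e\notin J}(\nabla_eh)^2 .
\]

Let $\Theta(0)$ be the partition function of $Q$ on $\Z^{\Lambda'}$. By \eqref{eq:GD}, the sum of $e^{-\chi\cdot Q\chi}$ is at most $\Theta(0)$. Averaging \eqref{eq:GD} over a Gaussian $f$ gives
\[
\sum_\chi e^{-\chi\cdot Q\chi+t\chi\cdot\chi}\le\det(\mathrm{Id}-tQ^{-1})^{-1/2}\,\Theta(0)\le N^C\Theta(0)\qquad\text{for }t=c\tau N^{-2}.
\]
Here we used that all conductances in $Q$ are at least $\tau$, so that $Q\ge 2t\,\mathrm{Id}$ and $\operatorname{tr}Q^{-1}\le C\tau^{-1}N^2\ln N$. Thus the terms with $\chi\cdot\chi>\delta^2N^4$ contribute at most $N^Ce^{-c\delta^2\tau N^2}\Theta(0)\le e^{-MN^{1+p}}\Theta(0)$. For the other terms, $\phi^N\in A$ implies $\mathrm d(h^N,A)\le C\delta$.

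Suppose that $\mathrm d(h^N,A)\le C\delta$ and $W(h)\le MN^{1+p}$. Round $h$, including its boundary values, down to the grid $\delta N(\Z+U)$ with $U$ uniform in $[0,1]$. Call the result $\bar h$. Each $|\nabla_e\bar h|$ is a multiple of $\delta N$ and has mean $|\nabla_eh|$. So
\[
\E|\nabla_e\bar h|^p\le\min\big\{|\nabla_eh|^p,\ (\delta N)^{p-1}|\nabla_eh|\big\}.
\]
Use the first bound on $J$ and the second off $J$. By Cauchy--Schwarz, the edges off $J$ contribute at most
\[
C(\delta N)^{p-1}N\big(MN^{1+p}/\tau\big)^{1/2}=O\big(N^{(3+5p)/4}\big)=o(N^{1+p}).
\]
Restoring the boundary values costs at most $C\delta^pN^{1+p}$. So for some value of $U$,
\[
(1-\delta)\beta\,\Ecal_0(\bar h^N)\le N^{-1-p}W(h)+C\delta^p+o(1).
\]
It follows that, whenever $\mathrm d(h^N,A)\le C\delta$, we have $W(h)\ge N^{1+p}(\Gamma-o(1))$, where
\[
\Gamma=\min\Big\{M,\ (1-\delta)\beta\inf_{\mathrm d(v,A)\le C'\delta}\Ecal(v)-C\delta^p\Big\}.
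\]

It remains to sum over the data we fixed. The integral of $\Theta(0)$ over the conductances off $J$ is at most $Z^0_{\Lambda_N;\beta}$, as it counts configurations that vanish on the endpoints of $J$. The last factor in \eqref{eq:J} bounds the sum over $J$ and its heights by $(1+N^Ce^{-\delta N^c})^{CN^2}\le2$. Therefore
\[
Z_N(A)\le\exp\big(-N^{1+p}(\Gamma-o(1))\big).
\]
Let $\delta\to0$ and $M\to\infty$. Since $A$ is closed and $\Ecal$ has compact sublevel sets, $\Gamma\to\beta\inf_A\Ecal$.\qed

\appendix

\section{Rare sets are sparse}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:rare}]
Let $X_0=X\cap B$ for a ball $B$ of radius $R$, and define
\[
X_{k+1}=\{x\in X_k:\ \text{some }y\in X_k\text{ has }a_k<|x-y|\le a_{k+1}/10\}.
\]
We say that the points of $X_k\setminus X_{k+1}$ have rank $k$. We first show that $X_K=\varnothing$ implies that $X_0$ is sparse.

Among the points of rank $k$, being within distance $a_k$ is an equivalence relation, and different classes are more than $a_{k+1}/10$ apart. Let $\Ccal_k$ contain one point from each class.

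We claim that a $*$-connected set with all ranks below $k$ has diameter at most $a_k$. This is vacuous for $k=0$. Assume it for $k$, and consider a $*$-connected set whose largest rank is $k$, attained at $x$. Its points at distance in $(a_k,a_{k+1}/10]$ from $x$ have rank below $k$. By the induction hypothesis the set cannot leave $B(x,2a_k+2)$. This proves the claim for $k+1$. It also places the set within distance $4a_k-1$ of a point of $\Ccal_k$, so $X_0$ is sparse.

If $x\in X_k$, unfolding the definition gives a \emph{witness}: a set of $2^k$ points of $X_0$ in $B(x,a_k/5)$. The two witnesses merged at each step are disjoint, since their base points are more than $a_k$ apart. The number $n_k$ of possible witnesses for a given $x$ satisfies $n_0=1$ and $n_{k+1}\le a_{k+1}^2n_k^2$. Hence $n_k\le(a^6)^{2^k}$.

Witnesses in different balls $B_j$ are disjoint. A union bound with $\varepsilon_*=a^{-6}/2$ therefore proves the lemma with $\delta_R=(2R+1)^2\,2^{-2^K}$. This tends to zero, because $\ln R\le4(3/2)^K\ln a$.
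\end{proof}

\begin{thebibliography}{AMMSS18}\small

\bibitem[AMMSS18]{AMMSS18} E.~Abbe, L.~Massouli\'e, A.~Montanari, A.~Sly, N.~Srivastava. Group synchronization on grids. \emph{Math. Stat. Learn.} 1 (2018).

\bibitem[AHPS21]{AHPS21} M.~Aizenman, M.~Harel, R.~Peled, J.~Shapiro. Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498.

\bibitem[BCM09]{BCM09} M.~Bernot, V.~Caselles, J.-M.~Morel. \emph{Optimal Transportation Networks}. Lecture Notes in Math. 1955, Springer, 2009.

\bibitem[BK07]{BK07} M.~Biskup, R.~Koteck\'y. Phase coexistence of gradient Gibbs states. \emph{Probab. Theory Related Fields} 139 (2007).

\bibitem[BW82]{BW82} R.~Brandenberger, C.~E.~Wayne. Decay of correlations in surface models. \emph{J. Stat. Phys.} 27 (1982).

\bibitem[DEG26]{DEG26} P.~Dario, D.~van Engelenburg, C.~Garban. The impact of disorder and non-convex interactions on delocalisation of height functions. arXiv:2604.24743.

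\bibitem[DRS12]{DRS12} B.~Durand, A.~Romashchenko, A.~Shen. Fixed-point tile sets and their applications. \emph{J. Comput. System Sci.} 78 (2012).

\bibitem[DL26]{DL26} T.~Durand, P.~Lammers. The BKT transition and surface tension differentiability. arXiv:2605.28473.

\bibitem[ES02]{ES02} A.~C.~D.~van Enter, S.~B.~Shlosman. First-order transitions for $n$-vector models in two and more dimensions: rigorous proof. \emph{Phys. Rev. Lett.} 89 (2002).

\bibitem[FILS78]{FILS78} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb, B.~Simon. Phase transitions and reflection positivity.~I. \emph{Comm. Math. Phys.} 62 (1978).

\bibitem[FS81]{FS81} J.~Fr\"ohlich, T.~Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} 81 (1981).

\bibitem[G01]{G01} P.~G\'acs. Reliable cellular automata with self-organization. \emph{J. Stat. Phys.} 103 (2001).

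\bibitem[GS24]{GS24} C.~Garban, A.~Sep\'ulveda. Statistical reconstruction of the GFF and KT transition. \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem[GS22]{GS22} C.~Garban, T.~Spencer. Continuous symmetry breaking along the Nishimori line. \emph{J. Math. Phys.} 63 (2022).

\bibitem[KS82]{KS82} R.~Koteck\'y, S.~B.~Shlosman. First-order phase transitions in large entropy lattice models. \emph{Comm. Math. Phys.} 83 (1982).

\bibitem[L23]{L23} P.~Lammers. A dichotomy theory for the height functions of the BKT transition. arXiv:2211.14365.

\bibitem[LL26]{LL26} B.~Laslier, E.~Lubetzky. GFF for 3D Ising interfaces in three moves of Tetris. arXiv:2611.16943.

\bibitem[OS25]{OS25} S.~Ott, F.~Schweiger. Quantitative delocalization for solid-on-solid models at high temperature and arbitrary tilt. arXiv preprint, 2025.

\bibitem[RS17]{RS17} O.~Regev, N.~Stephens-Davidowitz. An inequality for Gaussians on lattices. \emph{SIAM J. Discrete Math.} 31 (2017).

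\bibitem[S05]{S05} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304 (2005).

\end{thebibliography}

\end{document}
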